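\documentclass[11pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{results}{Main Results}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\hdim}{\operatorname{dim}_H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Fractal Geometry of Critical Brownian Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Brownian flow is critical if the gradient of its velocity field is logarithmically correlated. The basic example is Malliavin's canonical Brownian motion on the homeomorphisms of the circle, which is known to be H\"older continuous with an exponent that decays in time. We determine its exact regularity. We prove that the H\"older exponent of Airault and Ren is optimal and that the homeomorphism is singular at every positive time. We also compute its multifractal spectrum and give a KPZ formula for the Hausdorff dimension of the image of a set. The proofs use a family of measure-valued local martingales that behave like multiplicative cascades, although the flow has no independence between scales. For critical isotropic flows in any dimension we show that the dimension of a transported measure solves an explicit differential equation of Kaplan--Yorke type. We apply this to the Kraichnan model of turbulent transport at the boundary between its smooth and rough regimes.
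\end{abstract}

\section{Introduction}\label{sec:intro}

A Brownian flow moves all points of space at once by a Gaussian velocity field that is white in time. Smooth fields produce diffeomorphisms, while sufficiently rough fields can make trajectories split or coalesce \cite{LJR02}. Between these lies a critical class, in which the variance of a velocity increment over distance $r$ is of order $r^2\log(1/r)$. The flow then consists of homeomorphisms, but there is no longer an equation for its derivative.

The best known critical flow was introduced by Malliavin \cite{Mal99}. It is the Brownian motion associated with the Weil--Petersson, or $H^{3/2}$, metric on vector fields of the circle $\R/2\pi\mathbb Z$. It solves
\begin{align}\label{eq:canonical}
dX_t(x)=\sum_{m\ge2}\frac{\cos(mX_t(x))\,dB^m_t+\sin(mX_t(x))\,d\tilde B^m_t}{\sqrt{m^3-m}},\qquad X_0(x)=x,
\end{align}
where the $B^m$ and $\tilde B^m$ are independent Brownian motions. Malliavin and Fang \cite{Fan02} showed that $X_t$ is a H\"older continuous homeomorphism. Airault and Ren \cite{AR02} found an explicit exponent. In our normalization, with
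\begin{align*}
k=k_t:=\sqrt{1-e^{-t/2}},
\end{align*}
the map $X_t$ is H\"older of every order less than $(1-k)/(1+k)$. The H\"older continuity of the flow is the basis for the construction of Brownian motion on Jordan curves in \cite{AMT10}. Critical flows on spheres and on $\R^d$ were studied in \cite{FZ06,Luo08}.

These estimates limit how much regularity can be lost. To our knowledge it has remained open how much is actually lost, and in particular whether the Airault--Ren exponent is the true one. The purpose of this paper is to answer this question and to describe the fractal geometry that the flow creates. We say that $X_t$ has exponent $\alpha$ at $x$ if it maps $[x-r,x+r]$ to an interval of length $r^{\alpha+o(1)}$ as $r\to0$.

\begin{results}
For the canonical flow \eqref{eq:canonical} the following statements hold almost surely.
\begin{itemize}
\item For all $t>0$, neither $X_t$ nor its inverse is H\"older of any order greater than $(1-k)/(1+k)$ on any arc.
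\item For all $t>0$ the map $X_t$ is singular. It sends a set of full Lebesgue measure to a set of dimension $1-k^2$.
\item Given $t>0$ and $\frac{1-k}{1+k}<\alpha<\frac{1+k}{1-k}$, the points with exponent $\alpha$ form a set of Hausdorff dimension
\begin{align*}
f_t(\alpha):=1-k^{-2}\Bigl(1-\sqrt{\alpha(1-k^2)}\Bigr)^2.
\end{align*}
\item Given a deterministic Borel set $E$ of dimension $\delta$, for all $t\ge0$,
\begin{align*}
\hdim X_t(E)=\frac{\delta(1-k^2)}{1-k^2\delta}.
\end{align*}
\end{itemize}
For a critical flow on $\R^d$ (see Assumption \ref{assumption:flow}), the image at a given time $t$ of an exact-dimensional measure is almost surely exact-dimensional. Its dimension $D(t)$ solves
\begin{align*}
\dot D=\lambda_1+\dots+\lambda_m+(D-m)\lambda_{m+1}\qquad\text{when } m\le D\le m+1,
\end{align*}
with the explicit constants $\lambda_i$ of \eqref{eq:lyapunov}.
\end{results}

The distance between two particles is a one-dimensional diffusion, and its moments give the upper bounds in our dimension formulas on the circle. The lower bounds require us to produce exceptional points. For multiplicative cascades this is done with auxiliary random measures, following Kahane and Peyri\`ere \cite{KP76}, and Benjamini and Schramm \cite{BS09} proved their KPZ formula in this way. Those arguments use independence between scales. A flow has no such independence, since the Fourier modes that act on an interval depend on its whole history. For the same reason there is no evident zero-one law.

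We deal with the first difficulty by showing that certain products of powers of three interval lengths are, up to bounded factors, local martingales. This is enough to build a cascade whose weights are processes in time. For the second difficulty we study the total mass of the cascade by stochastic calculus. Alberts and Rifkind \cite{AR14} showed, for tree cascades with Brownian weights, that the logarithm of the total mass accumulates quadratic variation at the rate of the overlap, so that the mass vanishes only when the accumulated overlap diverges. We use the analogous identity, and bound the overlap in terms of the logarithm of the mass itself. This rules out extinction.

In higher dimensions the right side of our differential equation is the function whose zero defines the Kaplan--Yorke dimension. For smooth random dynamical systems, Ledrappier and Young \cite{LY88} identified this zero with the dimension of the sample measures. A smooth flow, however, cannot change dimensions in finite time. For the critical Kraichnan model the closest work we know is the recent preprint \cite{Kr26}, which studies the Sobolev regularity of a passive scalar in mean square in the incompressible case. Our result is almost sure, allows compressibility, and involves all the exponents $\lambda_i$. Its proof applies the covering argument of Douady and Oesterl\'e \cite{DO80} and the singular value estimate of Falconer \cite{Fal88} (see also \cite{JPS07}) over time steps whose length depends on the scale.

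Section \ref{sec:background} fixes notation and proves the basic martingale estimate. In Section \ref{sec:cascade} we construct the cascade process, and in Section \ref{sec:holder} we deduce the results on the circle. Section \ref{sec:higher} treats flows on $\R^d$ and is independent of Sections \ref{sec:cascade} and \ref{sec:holder}. Section \ref{sec:applications} contains the application to turbulent transport.

\section{Background and Notation}\label{sec:background}

\subsection{Critical Flows}

Let $v_m$ be continuous vector fields on $\R^d$ with $\sum_m v_m(x)v_m(y)^{\top}=K(x-y)$, where $K$ is continuous and even. Put $S(z)=2(K(0)-K(z))$. For constants $\beta_L>0$ and $\beta_N\ge0$ let
\begin{align*}
Q(z,w)=\beta_N\langle z,w\rangle\,\mathrm{Id}+\tfrac12(\beta_L-\beta_N)(zw^\top+wz^\top).
\end{align*}

\begin{assumption}\label{assumption:flow}
We assume that
\begin{itemize}
\item $S(z)=\log(1/|z|)\,\bigl(Q(z,z)+o(|z|^2)\bigr)$ as $z\to0$,
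\item for each $s\ge0$, the map $(t,x)\mapsto X_{s,t}(x)$ is a continuous version of the pathwise unique strong solution of the It\^o equation $dX=\sum_m v_m(X)\,dB^m$ started from $x$ at time $s$.
\end{itemize}
\end{assumption}

We write $X_t=X_{0,t}$. By uniqueness $X_t=X_{s,t}\circ X_s$ almost surely. The map $X_{s,t}$ is independent of the noise up to time $s$, and $X_{s,t}(y+\cdot)-y$ has the law of $X_{t-s}$ for every $y$. For the construction of such flows see \cite{Mal99,Fan02,LJR02,Luo08}.

From here through Section \ref{sec:holder}, $X$ is the canonical flow \eqref{eq:canonical}, lifted to $\R$. Almost surely, for all $t$, the map $X_t$ is an increasing homeomorphism with $X_t(x+2\pi)=X_t(x)+2\pi$ \cite{Mal99,Fan02}. Here $K(z)=\sum_{m\ge2}\cos(mz)/(m^3-m)$, so $K'$ is absolutely continuous and
\begin{align}\label{eq:kernel}
-K''(z)=\sum_{m\ge2}\frac{m\cos(mz)}{m^2-1}=-\log|2\sin(z/2)|+O(1).
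\end{align}
In particular $\beta_L=1$.

\subsection{Local Exponents}

Let $\underline\alpha_t(x)$ and $\overline\alpha_t(x)$ be the lower and upper limits of
\begin{align*}
\frac{\log|X_t([x-r,x+r])|}{\log r}
\end{align*}
as $r\to0$. When they agree we write $\alpha_t(x)$ for the common value. They control the distortion of dimension in the usual way.

\begin{lemma}\label{lemma:distortion}
Let $F\subset\R$ and $\alpha>0$. If $\overline\alpha_t\le\alpha$ on $F$ then $\hdim X_t(F)\ge\alpha^{-1}\hdim F$. If $\underline\alpha_t\ge\alpha$ on $F$ then $\hdim X_t(F)\le\alpha^{-1}\hdim F$.
\end{lemma}

\begin{proof}
For the first claim let $\alpha'>\alpha$. After splitting $F$ into countably many pieces, we may assume that $|X_t([x-r,x+r])|\ge r^{\alpha'}$ for all $x\in F$ and $r\le r_0$. If $U$ is a short interval, then every point of $F\cap X_t^{-1}(U)$ is within $|U|^{1/\alpha'}$ of an endpoint of $X_t^{-1}(U)$. Applying this to covers of $X_t(F)$ gives $\hdim F\le\alpha'\hdim X_t(F)$. For the second claim let $\alpha'<\alpha$. Then $F$ is a countable union of sets on which $X_t$ is $\alpha'$-H\"older.
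\end{proof}

\begin{definition}
For $q\in\R$ with $k_t^2q<1$, let
\begin{align*}
p_t(q):=\frac{q(1-k_t^2)}{1-k_t^2q},\qquad \ell_t(q):=\frac{(1-k_t^2q)^2}{1-k_t^2}.
\end{align*}
\end{definition}

Direct computation gives $p_0(q)=q$, $\ell_0(q)=1$ and
\begin{align}\label{eq:identities}
\partial_tp_t=\tfrac12p_t(p_t-1),\qquad q-p_t\ell_t=k_t^2q^2,\qquad p_t(\tilde q)-p_t(q)=\frac{\tilde q-q}{\sqrt{\ell_t(q)\ell_t(\tilde q)}}.
\end{align}
For $t>0$ the function $\ell_t$ is decreasing, $\ell_t(0)=e^{t/2}$, and
\begin{align}\label{eq:endpoints}
f_t(\ell_t(q))=1-k^2q^2,\qquad \alpha_-:=\ell_t(1/k)=\frac{1-k}{1+k},\qquad \alpha_+:=\ell_t(-1/k)=\frac{1+k}{1-k}.
\end{align}

We write $\D_n$ for the set of closed dyadic subintervals of $[0,1]$ of length $2^{-n}$, and $A_n(x)$ for a member of $\D_n$ containing $x$. For $A\in\D_n$ we let $A^*\subset[-1,2]$ be the concentric interval of three times the length. The law of the flow is rotation invariant, so it is enough to study points and subsets of $[0,1]$.

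\subsection{The Joint Motion of Two Intervals}\label{sec:intervals}

Fix $T>0$ and $R\in(3,2\pi)$, and let
\begin{align*}
\tau:=T\wedge\inf\{t:|X_t([-1,2])|\ge R\}.
\end{align*}

\begin{remark}\label{remark:localize}
Almost surely $\tau=T$ once $R$ is close enough to $2\pi$. An almost sure statement that holds on $[0,\tau]$ for every $R$ therefore holds on $[0,T]$.
\end{remark}

All intervals below are closed, non-degenerate and contained in $[-1,2]$. For such an interval put
\begin{align*}
\rho_I(t)=|X_t(I)|,\qquad L_I=-\log\rho_I,\qquad dN_I=d\rho_I/\rho_I.
\end{align*}
Let $H(I,J)$ be the convex hull of $I\cup J$. The constants in $C$, $O(1)$ and $\asymp$ are deterministic. They may depend on $T$, $R$ and the fixed parameters in use, but never on the intervals, the generation $n$, or a stopping time.

\begin{lemma}\label{lemma:covariation}
On $[0,\tau]$ we have $d\langle N_I,N_J\rangle=(L_{H(I,J)}+O(1))\,dt$.
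\end{lemma}

\begin{proof}
Let $I'$, $J'$ and $H'$ be the images of $I$, $J$ and $H(I,J)$ under $X_t$. Since $d\langle X(x),X(y)\rangle=K(X_t(x)-X_t(y))\,dt$, the rate in question is the average of $-K''(z-w)$ over independent uniform points $z\in I'$ and $w\in J'$. As $|z-w|\le|H'|\le R$, by \eqref{eq:kernel} it suffices to bound the mean of the non-negative variable $\log(|H'|/|z-w|)$. If the gap between $I'$ and $J'$ is at least $|H'|/3$, this variable is at most $\log3$. Otherwise one of $I'$ and $J'$ has length at least $|H'|/3$. Then $(z-w)/|H'|$ has a density bounded by $3$, and the mean is at most $6$.
\end{proof}

The next lemma is our substitute for independence. For a single interval it is a moment estimate of the kind used in \cite{AR02}.

\begin{lemma}\label{lemma:product}
Let $H=H(I,J)$, let $k_T^2q_i<1$ for $i=1,2,3$, and put
\begin{align*}
Y_t=\Bigl(\frac{\rho_I(t)}{\rho_H(t)}\Bigr)^{p_t(q_1)}\Bigl(\frac{\rho_J(t)}{\rho_H(t)}\Bigr)^{p_t(q_2)}\rho_H(t)^{p_t(q_3)}.
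\end{align*}
Let $(N_1,N_2,N_3)=(N_I-N_H,\,N_J-N_H,\,N_H)$, and let $\mathcal E$ be the stochastic exponential of $\sum_i\int p_t(q_i)\,dN_i$. Then $Y_t\asymp Y_0\,\mathcal E_t$ on $[0,\tau]$. In particular $\E[Y_\sigma]\le CY_0$ for every stopping time $\sigma\le\tau$.
\end{lemma}

\begin{proof}
Let $(U_1,U_2,U_3)=(L_I-L_H,\,L_J-L_H,\,L_H)$. Each of the pairs $(I,J)$, $(I,H)$ and $(J,H)$ has hull $H$. Lemma \ref{lemma:covariation} and It\^o's formula therefore give
\begin{align*}
d\langle N_i,N_j\rangle=(\delta_{ij}U_i+O(1))\,dt,\qquad dU_i=-dN_i+(\tfrac12U_i+O(1))\,dt.
\end{align*}
Write $p_i=p_t(q_i)$, so that $\log Y=-\sum_ip_iU_i$. Then
\begin{align*}
d\log Y-d\log\mathcal E=\sum_i\bigl(-\partial_tp_i-\tfrac12p_i+\tfrac12p_i^2\bigr)U_i\,dt+O(1)\,dt,
\end{align*}
and the sum vanishes by \eqref{eq:identities}. The last claim holds because $\mathcal E$ is a positive local martingale.
\end{proof}

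\section{A Cascade Process Driven by the Flow}\label{sec:cascade}

Throughout this section we fix $q\in\R$ and a probability measure $\mu$ on $[0,1]$ with the following properties.

\begin{assumption}\label{assumption:frostman}
There is a $\delta\in(0,1]$ such that
\begin{itemize}
\item $\mu(I)\le C|I|^\delta$ for all intervals $I$,
\item $k_T^2q^2<\delta$.
\end{itemize}
\end{assumption}

The second condition implies $k_T^2q<1$. We abbreviate $p_t=p_t(q)$ and $\ell_t=\ell_t(q)$. Our goal is the following theorem, which supplies all of the lower bounds on the circle.

\begin{theorem}\label{theorem:points}
Under Assumption \ref{assumption:frostman}, almost surely the set
\begin{align*}
F=\{x\in\operatorname{supp}\mu:\ \alpha_t(x)=\ell_t(q)\text{ for all }t\le T\}
\end{align*}
has Hausdorff dimension at least $\delta-k_T^2q^2$. If $q=0$ then $F$ has full $\mu$-measure.
\end{theorem}

\subsection{The Weights}

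Attach to each interval $I$ the stochastic exponential $Z_t(I)$ of $\int_0^t p_s\,dN_I(s)$. Lemma \ref{lemma:product} with $I=J$ shows that
\begin{align}\label{eq:Z}
Z_t(I)\asymp\rho_I(t)^{p_t}|I|^{-q},\qquad t\le\tau.
\end{align}
Taking $q_1=q_2=q_3=q$ in the same lemma then gives, for stopping times $\sigma\le\tau$,
\begin{align}\label{eq:branching}
\E\left[\frac{Z_\sigma(I)Z_\sigma(J)}{Z_\sigma(H(I,J))}\right]\le C.
\end{align}
Thus the hull plays the part of the last common ancestor in a tree cascade. Next we show that weighting by $Z(I)$ makes the intervals containing $I$ follow the exponent $\ell_t$. Let
\begin{align*}
\Delta_t(H):=\sup_{s\le t}|L_H(s)-\ell_sL_H(0)|.
\end{align*}

\begin{lemma}\label{lemma:rooted}
For each $\eps>0$ there are $a,C>0$ such that, for all $I\subset H$ with $|H|\le1$, all stopping times $\sigma\le\tau$ and all $u>0$,
\begin{align*}
\E\bigl[Z_\sigma(I);\ \Delta_\sigma(H)\ge\eps\log(1/|H|)+u\bigr]\le Ce^{-au}.
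\end{align*}
\end{lemma}

\begin{proof}
Choose $\tilde q<q$ so close to $q$ that $\tilde\ell_t:=\sqrt{\ell_t(q)\ell_t(\tilde q)}$ is within $\eps$ of $\ell_t$ on $[0,T]$. Apply Lemma \ref{lemma:product} with $J=H$, $q_1=q_2=q$ and $q_3=\tilde q$. By \eqref{eq:identities} and \eqref{eq:Z},
\begin{align*}
\frac{Y_t}{Y_0}\asymp Z_t(I)\exp\Bigl\{\frac{q-\tilde q}{\tilde\ell_t}\bigl(L_H(t)-\tilde\ell_tL_H(0)\bigr)\Bigr\}.
\end{align*}
Let $\sigma'$ be the first time that $L_H(t)-\ell_tL_H(0)\ge\eps L_H(0)+u$. If $\sigma'\le\sigma$, then the exponential at time $\sigma'$ is at least $e^{au}$ for a constant $a>0$. Since $Z(I)$ is a supermartingale,
\begin{align*}
\E[Z_\sigma(I);\sigma'\le\sigma]\le\E[Z_{\sigma'}(I);\sigma'\le\sigma]\le Ce^{-au}\,\E[Y_{\sigma'\wedge\sigma}]/Y_0\le Ce^{-au}.
\end{align*}
Deviations in the other direction are treated in the same way with $\tilde q>q$.
\end{proof}

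\subsection{Moments and Non-Extinction}

For $A\in\D_j$ and $n\ge j$ define the level $n$ cascade
\begin{align*}
\Gamma^{(n)}_t(A):=\sum_{I\in\D_n,\ I\subset A}\mu(I)Z_t(I),\qquad M^{(n)}_t:=\Gamma_t^{(n)}([0,1]).
\end{align*}
These are continuous local martingales in $t$, though there is no reason for them to be martingales in $n$. Fix $\gamma$ with $0<\gamma<\delta-k_T^2q^2$.

\begin{lemma}\label{lemma:moment}
There is an $\eta\in(0,1)$ such that, for all $n\ge j$, all $A\in\D_j$ and all stopping times $\sigma\le\tau$,
\begin{align*}
\E\bigl[\Gamma_\sigma^{(n)}(A)^{1+\eta}\bigr]\le C\mu(A)2^{-j\eta\gamma}.
\end{align*}
\end{lemma}

\begin{proof}
All processes are evaluated at time $\sigma$. Write $\Q_I[\,\cdot\,]=\E[Z(I)\,\cdot\,]$, which is integration against a measure of mass at most one. The left side equals $\sum_{I\subset A}\mu(I)\Q_I[\Gamma^{(n)}(A)^\eta]$. It therefore suffices to bound $\Q_I[\Gamma^{(n)}(A)^\eta]$ by $C2^{-j\eta\gamma}$ for each $I\in\D_n$ contained in $A$.

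Let $P=\max_{t\le T}|p_t|$. If $I\subset H$ and $|H|\le1$, then \eqref{eq:Z} and \eqref{eq:identities} give
\begin{align*}
\log Z(H)\le k_T^2q^2\log(1/|H|)+P\Delta(H)+O(1).
\end{align*}
Apply Lemma \ref{lemma:rooted} with $\eps$ so small that $k_T^2q^2+P\eps\le\delta-\gamma$. Choose $b>0$ with $bP<a$. Then
\begin{align}\label{eq:small_moment}
\Q_I[Z(H)^b]\le C|H|^{-b(\delta-\gamma)}.
\end{align}
We set $\eta=b/(1+b)$.

For $j\le i\le n$, let $\mathcal J_i$ consist of those $J\in\D_n$ that are equal to $I$ or lie to its right, and that satisfy $2^{-i-1}<|H(I,J)|\le2^{-i}$. Let $H^-$ and $H^+$ have the same left endpoint as $I$, and lengths $2^{-i-1}\vee2^{-n}$ and $2^{-i}$ respectively. For $J\in\mathcal J_i$ we have $I\subset H^-\subset H(I,J)\subset H^+$. Since $X_\sigma$ is monotone, \eqref{eq:Z} implies
\begin{align*}
Z(H(I,J))\le CZ^*,\qquad Z^*:=Z(H^-)+Z(H^+),
\end{align*}
whatever the sign of $p_\sigma$. Put $W=\sum_{J\in\mathcal J_i}\mu(J)Z(J)/Z(H(I,J))$. By \eqref{eq:branching}, $\Q_I[W]\le C\mu(H^+)\le C2^{-i\delta}$. H\"older's inequality and \eqref{eq:small_moment} now give
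\begin{align*}
\Q_I\Bigl[\Bigl(\sum_{J\in\mathcal J_i}\mu(J)Z(J)\Bigr)^\eta\Bigr]\le C\,\Q_I[W]^\eta\,\Q_I[(Z^*)^b]^{1-\eta}\le C2^{-i\eta\gamma}.
\end{align*}
The intervals to the left of $I$ are treated symmetrically. Every $J\in\D_n$ contained in $A$ lies in one of these classes. We conclude by summing over $i\ge j$, using the subadditivity of $x\mapsto x^\eta$.
\end{proof}

The following lemma takes the place of a zero-one law. It starts from the analogue of the overlap formula of \cite{AR14}.

\begin{lemma}\label{lemma:positive}
We have $\lim_{u\downarrow0}\sup_n\P(M_\tau^{(n)}<u)=0$.
\end{lemma}

\begin{proof}
Write $M=M^{(n)}$, and $w(I)=\mu(I)Z_t(I)$ for $I\in\D_n$. By Lemma \ref{lemma:covariation},
\begin{align}\label{eq:overlap}
d\langle M\rangle=p_t^2\sum_{I,J\in\D_n}w(I)w(J)\bigl(L_{H(I,J)}+O(1)\bigr)\,dt.
\end{align}
Fix $\theta>0$ with $(1+\eta)\theta<\eta\gamma$, and let $h>1$. Let $\sigma$ be the first time $t\le\tau$ at which, for some $j\le n$ and $A\in\D_j$,
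\begin{align*}
\Gamma_t^{(n)}(A)\ge h2^{-\theta j}\qquad\text{or}\qquad L_A(t)\ge h(1+j).
\end{align*}
Set $\sigma=\tau$ if there is no such time.

For a given $A$, apply Lemma \ref{lemma:moment} at the first time that the first inequality holds, capped at $\tau$. This bounds the probability that it holds somewhere on $[0,\tau]$ by $Ch^{-1}\mu(A)2^{j((1+\eta)\theta-\eta\gamma)}$. For the second inequality use Lemma \ref{lemma:product} in the same way, with $I=J=A$ and $q_3=-1$. Since $p_t(-1)\le-c<0$ on $[0,T]$, the bound is $C2^je^{-ch(1+j)}$. Summing over $A$ and $j$ shows that $\P(\sigma<\tau)\le\eps(h)$, where $\eps(h)$ does not depend on $n$ and tends to zero as $h\to\infty$.

Let $m(I,J)\le n$ be the least $j$ such that $H(I,J)$ contains a member of $\D_j$. Before time $\sigma$ we have $M<h$ and $L_{H(I,J)}\le h(1+m(I,J))$. If $m(I,J)>j$, then the members of $\D_j$ containing $I$ and $J$ are equal or adjacent. Hence, for each $I$,
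\begin{align*}
\sum_Jw(J)m(I,J)\le\sum_{j\ge0}\min\bigl(M,3h2^{-\theta j}\bigr)\le CMV,\qquad V:=\log\frac{eh}{M}\ge1.
\end{align*}
By \eqref{eq:overlap} it follows that $d\langle M\rangle/M^2\le C_hV\,dt$ on $[0,\sigma)$. But
\begin{align*}
dV=-\frac{dM}{M}+\frac{d\langle M\rangle}{2M^2},
\end{align*}
so $e^{-C_ht}V_{t\wedge\sigma}$ is a positive local supermartingale. As $M_0=1$, we get $\E[V_\sigma]\le e^{C_hT}\log(eh)$. For $u<1$ Markov's inequality gives
\begin{align*}
\P(M_\tau<u)\le\eps(h)+\frac{e^{C_hT}\log(eh)}{\log(eh/u)}.
\end{align*}
Let $u\downarrow0$ and then $h\to\infty$.
\end{proof}

\subsection{The Limiting Measure}

\begin{proof}[Proof of Theorem \ref{theorem:points}]
By Lemma \ref{lemma:moment} and a diagonal argument, there is a subsequence along which $\Gamma_\tau^{(n)}(A)$ converges weakly in $L^{1+\eta}(\P)$ for every dyadic $A$. The limits $\Gamma(A)$ are non-negative and additive, and
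\begin{align}\label{eq:limit_moment}
\sum_{A\in\D_j}\E[\Gamma(A)^{1+\eta}]\le C2^{-j\eta\gamma}.
\end{align}
They define a measure on the boundary of the dyadic tree, which has no atoms by \eqref{eq:limit_moment}. We may therefore regard $\Gamma$ as a measure on $[0,1]$. It is carried by $\operatorname{supp}\mu$.

Let $\Omega_0$ be the event that $\Gamma=0$. Along the subsequence,
\begin{align*}
0=\lim\E[M_\tau^{(n)};\Omega_0]\ge u\Bigl(\P(\Omega_0)-\sup_n\P(M^{(n)}_\tau<u)\Bigr)
\end{align*}
for every $u>0$. Lemma \ref{lemma:positive} gives $\P(\Omega_0)=0$.

Let $\gamma'<\gamma$. By \eqref{eq:limit_moment}, the intervals $A\in\D_j$ with $\Gamma(A)>2^{-j\gamma'}$ have expected total mass at most $C2^{-j\eta(\gamma-\gamma')}$. By Borel--Cantelli, almost surely $\Gamma(A_j(x))\le2^{-j\gamma'}$ for $\Gamma$-almost every $x$ and all large $j$. The mass distribution principle shows that every set of full $\Gamma$-measure has dimension at least $\gamma$.

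Now fix $\eps>0$. Call $A\in\D_j$, $j\ge2$, bad if $\Delta_\tau(A)\vee\Delta_\tau(A^*)\ge2\eps j$. By weak convergence and Lemma \ref{lemma:rooted},
\begin{align*}
\E[\Gamma(A);A\text{ bad}]=\lim\sum_{I\in\D_n,\ I\subset A}\mu(I)\,\E[Z_\tau(I);A\text{ bad}]\le C\mu(A)e^{-a\eps j}.
\end{align*}
So almost surely $\Gamma$-almost every $x$ lies in only finitely many bad intervals. Letting $\eps\downarrow0$ along a sequence, we find for $\Gamma$-almost every $x$ that the images of both $A_j(x)$ and $A_j(x)^*$ have length $2^{-j(\ell_t+o(1))}$, uniformly in $t\le\tau$. For $2^{-j}\le r\le2^{-j+1}$ we have
\begin{align}\label{eq:sandwich}
A_j(x)\subset[x-r,x+r]\subset A_{j-1}(x)^*,
\end{align}
and hence $\alpha_t(x)=\ell_t$ for all $t\le\tau$. The first claim follows from Remark \ref{remark:localize} on letting $\gamma\uparrow\delta-k_T^2q^2$. If $q=0$ then all weights equal one and $\Gamma=\mu$, which gives the second.
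\end{proof}

\section{H\"older Continuity and Dimension on the Circle}\label{sec:holder}

We now state the results on the circle in full. Recall that $k$ and $\alpha_\pm$ depend on $t$.

\begin{theorem}\label{theorem:holder}
Almost surely the following hold for all $t>0$.
\begin{enumerate}[(i)]
\item The maps $X_t$ and $X_t^{-1}$ are H\"older of every order less than $\frac{1-k}{1+k}$. Neither is H\"older of any order greater than $\frac{1-k}{1+k}$ on any arc.
\item We have $\alpha_t(x)=e^{t/2}$ for Lebesgue-almost every $x$. Hence $X_t$ is singular, and it maps a set of full measure to a set of dimension $1-k^2$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{theorem:spectrum}
For each $t>0$ and $\alpha\in(\alpha_-,\alpha_+)$, almost surely $\hdim\{\alpha_t=\alpha\}=f_t(\alpha)$. Moreover, almost surely
\begin{align*}
\hdim\{\alpha_t\in U\}=\sup_Uf_t
\end{align*}
for all $t>0$ and all open intervals $U\subset(0,\infty)$ that meet $[\alpha_-,\alpha_+]$.
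\end{theorem}

\begin{theorem}\label{theorem:kpz}
\begin{enumerate}[(i)]
\item Let $E$ be a deterministic Borel set of dimension $\delta$. Almost surely $\hdim X_t(E)=p_t(\delta)$ for all $t\ge0$.
\item Almost surely, for all $t>0$ and all sets $E$ of dimension $\delta>0$,
\begin{align}\label{eq:compression}
\hdim X_t(E)\ge\frac{\delta(1-k^2)}{(1+k\sqrt{1-\delta})^2}.
\end{align}
For each $t>0$ and $\delta\in(0,1]$, equality is almost surely attained by a random set.
\end{enumerate}
\end{theorem}

\begin{remark}
The right side of \eqref{eq:compression} is exactly the bound proved by Prause and Smirnov \cite{PS11} for maps of the line with a $k$-quasiconformal extension. Their theorem does not apply here, since $X_t$ is not quasisymmetric (see \cite{AMT10}). Our result shows that the canonical flow nevertheless obeys their bound and attains it.
\end{remark}

We first collect the upper bounds. The H\"older continuity in the next lemma is the known estimate (see \cite{AR02,AMT10}). We include it since it follows from the same count.

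\begin{lemma}\label{lemma:upper}
Almost surely, for all $t>0$, the maps $X_t$ and $X_t^{-1}$ are H\"older of every order less than $\alpha_-$, and
\begin{align*}
\hdim\{\underline\alpha_t\le\alpha\}&\le f_t(\alpha)\quad\text{for }\alpha_-\le\alpha\le e^{t/2},\\
\hdim\{\overline\alpha_t\ge\alpha\}&\le f_t(\alpha)\quad\text{for }e^{t/2}\le\alpha\le\alpha_+.
\end{align*}
\end{lemma}

\begin{proof}
Let $k_T^2q<1$ and $\eps>0$, and put
\begin{align*}
\Sigma_j(t)=\sum_{A\in\D_j}\bigl(\rho_A(t)^{p_t(q)}+\rho_{A^*}(t)^{p_t(q)}\bigr).
\end{align*}
By Lemma \ref{lemma:product}, $\E[\Sigma_j(\sigma)]\le C2^{j(1-q)}$ for all stopping times $\sigma\le\tau$. The probability that $\Sigma_j$ reaches $2^{j(1-q+\eps)}$ by time $\tau$ is therefore at most $C2^{-j\eps}$. By Borel--Cantelli and Remark \ref{remark:localize}, almost surely $\Sigma_j(t)\le2^{j(1-q+o(1))}$ for all $t>0$ and all rational $q$ with $k_t^2q<1$.

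Fix such $t$ and $q$. By \eqref{eq:identities}, there are at most $2^{j(1-k^2q^2+o(1))}$ intervals $A\in\D_j$ with
\begin{align*}
\rho_{A^*}(t)\ge2^{-j\ell_t(q)}\quad\text{if }q>0,\qquad\qquad\rho_A(t)\le2^{-j\ell_t(q)}\quad\text{if }q<0.
\end{align*}
If $|q|>1/k$ there are none for large $j$. Letting $q\downarrow1/k$ gives the H\"older continuity of $X_t$. Letting $q\uparrow-1/k$ gives that of $X_t^{-1}$, because $1/\alpha_+=\alpha_-$.

If $0<q<1/k$, then by \eqref{eq:sandwich} each point of $\{\underline\alpha_t<\ell_t(q)\}$ lies in infinitely many of the intervals just counted. This set therefore has dimension at most $1-k^2q^2$. The same holds for $\{\overline\alpha_t>\ell_t(q)\}$ if $-1/k<q<0$. Now use \eqref{eq:endpoints}, the continuity of $f_t$, and $f_t(e^{t/2})=1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theorem:holder} and \ref{theorem:spectrum}]
Apply Theorem \ref{theorem:points} to normalized Lebesgue measure on each dyadic interval, for all rational $T$ and $q$ with $k_T|q|<1$. If $k_t|q|<1$, then there is a rational $T\ge t$ with $k_T|q|<1$. Hence almost surely, for all $t>0$ and all rational $q\in(-1/k,1/k)$, the set $\{\alpha_t=\ell_t(q)\}$ has dimension at least $f_t(\ell_t(q))>0$ in every arc. The values $\ell_t(q)$ so obtained are dense in $(\alpha_-,\alpha_+)$.

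If $X_t$ is $\alpha$-H\"older on an open arc, then $\underline\alpha_t\ge\alpha$ there, so $\alpha\le\alpha_-$. If $X_t^{-1}$ is $\alpha$-H\"older on an open arc, then $\overline\alpha_t\le1/\alpha$ on the preimage of that arc, so $\alpha\le1/\alpha_+$. With Lemma \ref{lemma:upper} this proves Theorem \ref{theorem:holder}(i). The case $q=0$ of Theorem \ref{theorem:points} gives $\alpha_t=e^{t/2}>1$ almost everywhere, and so $X_t'=0$ almost everywhere. Lemma \ref{lemma:distortion} gives the dimension of the image of $\{\alpha_t=e^{t/2}\}$, which completes part (ii).

The function $f_t$ increases up to $e^{t/2}$ and decreases afterwards. The second statement of Theorem \ref{theorem:spectrum} thus follows from the first paragraph and Lemma \ref{lemma:upper}. For the first statement, combine that lemma with Theorem \ref{theorem:points} for $T=t$ and the $q$ that satisfies $\ell_t(q)=\alpha$.
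\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:kpz}]
For (i) we may assume $E\subset[0,1]$. The upper bound is trivial if $\delta=1$, so let $\delta<q<1$. For each $n$ take a countable cover of $E$ by intervals with $\sum|I|^q\le4^{-n}$. Apply Lemma \ref{lemma:product} at a hitting time, first for finite subfamilies and then by monotone convergence for the whole cover. This gives
\begin{align*}
\P\Bigl(\sup_{t\le\tau}\sum_I\rho_I(t)^{p_t(q)}>2^{-n}\Bigr)\le C2^{-n}.
\end{align*}
By Borel--Cantelli and Remark \ref{remark:localize}, almost surely $\hdim X_t(E)\le p_t(q)$ for all $t$. Let $q\downarrow\delta$.

For the lower bound assume $\delta>0$ and take $q=\delta$, so that $k_T^2q^2<\delta$. By Frostman's lemma, for each $\delta'\in(k_T^2\delta^2,\delta)$ there is a measure supported on a compact subset of $E$ that satisfies Assumption \ref{assumption:frostman} with exponent $\delta'$. Theorem \ref{theorem:points} and Lemma \ref{lemma:distortion} show that almost surely, for all rational $T$ and all $t\le T$,
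\begin{align*}
\hdim X_t(E)\ge\frac{\delta-k_T^2\delta^2}{\ell_t(\delta)}.
\end{align*}
As $T\downarrow t$ the right side tends to $p_t(\delta)$, by \eqref{eq:identities}.

For (ii) let $\alpha=\ell_t(-\sqrt{1-\delta}/k)\in[e^{t/2},\alpha_+)$. Then $f_t(\alpha)=\delta$, and the right side of \eqref{eq:compression} is $\delta/\alpha$. For $\alpha'\in(\alpha,\alpha_+)$ the set $\{\overline\alpha_t\ge\alpha'\}$ has dimension less than $\delta$ by Lemma \ref{lemma:upper}. Removing it from $E$ leaves a set of dimension $\delta$, so Lemma \ref{lemma:distortion} gives $\hdim X_t(E)\ge\delta/\alpha'$. Let $\alpha'\downarrow\alpha$. Equality holds for $E=\{\alpha_t=\alpha\}$, by Theorem \ref{theorem:spectrum} and Lemma \ref{lemma:distortion}.
\end{proof}

\section{Transported Measures in Higher Dimensions}\label{sec:higher}

Now let $X$ be any flow on $\R^d$ satisfying Assumption \ref{assumption:flow}. For a deterministic probability measure $\mu$ let $\mu_t=\mu\circ X_t^{-1}$. The lower and upper local dimensions of $\mu$ at $x$ are the lower and upper limits of $\log\mu(B(x,r))/\log r$ as $r\to0$, where balls are closed. The measure has \emph{exact dimension} $\delta$ if both equal $\delta$ at $\mu$-almost every point. Define
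\begin{align}\label{eq:lyapunov}
\lambda_i:=\frac{(d-i)\beta_N-i\beta_L}{2},\qquad\Lambda(s):=\min_{0\le m<d}\bigl\{\lambda_1+\dots+\lambda_m+(s-m)\lambda_{m+1}\bigr\}.
\end{align}
The $\lambda_i$ decrease, so for $m\le s\le m+1$ the minimum is attained at $m$. Let $D_\delta$ be the solution of $\dot D=\Lambda(D)$ with $D(0)=\delta$.

\begin{theorem}\label{theorem:KY}
Under Assumption \ref{assumption:flow}, if $\mu$ has exact dimension $\delta$, then for each $t\ge0$ the measure $\mu_t$ almost surely has exact dimension $D_\delta(t)$.
\end{theorem}

The idea is that at scale $e^{-L}$ the flow is nearly linear for a time of order $1/L$. We estimate the effect of one such step and then iterate. In this section $T$ denotes the length of a step after rescaling, and $\sigma_i$ denotes a singular value.

\subsection{Linearization at a Single Scale}

Let $Q_L(z,w)$ be $e^{2L}/L$ times the covariance of the velocity increments from $0$ to $e^{-L}z$ and from $0$ to $e^{-L}w$. Explicitly,
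\begin{align*}
Q_L(z,w)=\frac{e^{2L}}{2L}\Bigl(S(e^{-L}z)+S(e^{-L}w)-S(e^{-L}(z-w))\Bigr).
\end{align*}
By Assumption \ref{assumption:flow}, $Q_L\to Q$ locally uniformly as $L\to\infty$. Hence $Q$ is a bilinear covariance, and there is a matrix-valued Brownian motion $G$ with $\E[(G_1z)(G_1w)^\top]=Q(z,w)$. Let $\Psi$ solve the It\^o equation $d\Psi=dG\,\Psi$ with $\Psi_0=\mathrm{Id}$. Its law is invariant under orthogonal conjugation.

We use the following result of Le Jan \cite{LJ85} (see also \cite{BH86}). For orthonormal vectors $z_1,\dots,z_m$, the process $\log|\Psi_uz_1\wedge\dots\wedge\Psi_uz_m|$ is a Brownian motion, possibly of zero variance, with drift $\lambda_1+\dots+\lambda_m$.

Let $\sigma_1\ge\dots\ge\sigma_d$ be the singular values of $\Psi_T$, and let $\Xi=\max_i|\log\sigma_i-\lambda_iT|$. The product $\sigma_1\cdots\sigma_m$ is comparable to the largest of the volumes above as the $z_i$ run over the coordinate vectors. Consequently
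\begin{align}\label{eq:Xi}
\E[e^{b\,\Xi}]\le Ce^{Cb^2T},\qquad0\le b\le1,
\end{align}
with $C$ independent of $T$ and $b$.

\begin{remark}\label{remark:invariant}
A computation from the definition of $Q$ gives $\Lambda(d)=-\frac12\operatorname{Var}(\tr G_1)\le0$. Since $\Lambda(0)=0$, the equation $\dot D=\Lambda(D)$ preserves $[0,d]$.
\end{remark}

\begin{lemma}\label{lemma:linear}
Let $\Phi^L_u(z)=e^L\bigl(X_{u/L}(e^{-L}z)-X_{u/L}(0)\bigr)$. Fix $T,R>0$ and $p>d+1$. There is a constant $C$ such that, for all large $L$ and all $u\le T$,
\begin{enumerate}[(i)]
\item $\P(|\Phi_u^L(z)|\le1)\le C|z|^{-p}$ for all $z\ne0$,
\item $\E\bigl[\sup_{|z|\le R}|\Phi_u^L(z)|^p\bigr]\le C$.
\end{enumerate}
Moreover $\Phi_T^L\to\Psi_T$ in law as $L\to\infty$, for the topology of locally uniform convergence.
\end{lemma}

\begin{proof}
We have $\tr S(z)\le C|z|^2(1+\log_+(1/|z|))$ for all $z$. For $L\ge1$, the martingale $Y_u=\Phi_u^L(z)-\Phi_u^L(w)$ therefore has total quadratic variation growing at rate at most
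\begin{align*}
C|Y|^2\bigl(1+L^{-1}\log_+(1/|Y|)\bigr).
\end{align*}
Take $w=0$ and $|z|>1$. By It\^o's formula $e^{-C_pu}|Y_u|^{-p}$ is a supermartingale until $|Y|$ hits $1$. This gives (i).

Next let $a=|z-w|\le1$. Since $y^p\log_+(1/y)\le y^p\log(1/a)+a^p$ for all $y>0$, It\^o's formula and Gronwall's inequality give
\begin{align*}
\E|Y_u|^p\le Ca^p\exp\bigl\{C_pT(1+L^{-1}\log(1/a))\bigr\}\le Ca^{p-1}
\end{align*}
once $L\ge C_pT$. Kolmogorov's criterion now gives (ii), as well as the tightness of $\Phi_T^L$.

Finally, $(\Phi^L_u(z_i))_{i\le n}$ solves the martingale problem with no drift and diffusion matrix $(Q_L(y_i,y_j))_{i,j\le n}$. These coefficients converge locally uniformly to those of $(\Psi_uz_i)_{i\le n}$, whose equation is linear and hence well posed. The solutions therefore converge in law \cite[Theorem 11.1.4]{SV79}, which identifies the limit.
\end{proof}

\subsection{The Lower Bound}

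\begin{proposition}\label{prop:lower}
Suppose that $0<s_0\le d$, and that $x$ satisfies $\mu(B(x,r))\le Cr^{s_0}$ for all $r$. Then for each $t_1$, almost surely the lower local dimension of $\mu_{t_1}$ at $X_{t_1}(x)$ is at least $D_{s_0}(t_1)$.
\end{proposition}

\begin{proof}
Let $s(t)$ solve $\dot s=\Lambda(s)-\eps$ with $s(0)=s_0$. For small $\eps>0$ it stays in an interval $[s_*,d]$, with $s_*>0$, up to time $t_1$. For $\eta\in(0,1)$ and $L\in\mathbb Z$ let
\begin{align*}
g(t,L):=\E\bigl[\mu_t(B(X_t(x),e^{-L}))^\eta\bigr].
\end{align*}
We will find $\eta$ and $C_0$ such that
\begin{align}\label{eq:g_claim}
g(t,L)\le C_0e^{-\eta s(t)L}\qquad\text{for all }t\le t_1,\ L\in\mathbb Z.
\end{align}
Markov's inequality and Borel--Cantelli then bound the lower local dimension from below by $s(t_1)$, and we let $\eps\downarrow0$.

\emph{One step.} Let $J$ be a positive integer. Put $c_{-J}(L)=1$, and for $j>-J$ put
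\begin{align*}
c_j(L)=\sup_\pi\E\bigl[\pi\{z:|\Phi_T^L(z)|\le1\}^\eta\bigr],
\end{align*}
where $\pi$ runs over probability measures on the annulus $\{e^{j-1}<|z|\le e^j\}$. Suppose $L>0$ and $t'=t-T/L\ge0$. Let $\nu$ be the image of $\mu_{t'}$ under $y\mapsto e^L(y-X_{t'}(x))$. Given the noise up to time $t'$, the mass $\mu_t(B(X_t(x),e^{-L}))$ has the law of $\nu\{|\Phi|\le1\}$, where $\Phi$ is an independent copy of $\Phi_T^L$. Split $\nu$ over the ball of radius $e^{-J}$ and the annuli. By subadditivity,
\begin{align}\label{eq:g_recursion}
g(t,L)\le\sum_{j\ge-J}c_j(L)\,g(t-T/L,\,L-j).
\end{align}

\emph{The coefficients.} Let $\omega$ be uniform on the unit sphere and independent of $\Psi_T$, and let $w_j=\P(|\Psi_T\omega|\le2e^{1-j}\mid\Psi_T)$. For $j>-J$ we have
\begin{align}\label{eq:c_limit}
\limsup_{L\to\infty}c_j(L)\le\sup_\pi\E\bigl[\pi\{z:|\Psi_Tz|\le2\}^\eta\bigr]\le\E[w_j^\eta].
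\end{align}
For the first inequality, use Lemma \ref{lemma:linear} to couple $\Phi_T^L$ and $\Psi_T$ so that, with probability tending to one, they differ by at most $1$ on the annulus. For the second, conjugate $\Psi_T$ by an independent Haar orthogonal matrix and apply Jensen's inequality to that matrix.

If $\xi$ is a standard Gaussian vector, then $\xi/|\xi|$ is uniform and independent of $|\xi|$. So for fixed $\Psi_T$ and $r>0$,
\begin{align*}
\P(|\xi|\le1)\,\P(|\Psi_T\omega|\le r)\le\P(|\Psi_T\xi|\le r)\le\prod_{i=1}^d\min(1,r/\sigma_i).
\end{align*}
For $m\le s\le m+1\le d$ let $\varphi^s=\sigma_1\cdots\sigma_m\sigma_{m+1}^{s-m}$ be Falconer's singular value function. The last display gives $w_j\le Ce^{-js}/\varphi^s$. Also $w_j\le1$, and $w_j=0$ if $e^{j-1}\sigma_d>2$.

Consider $\sum_je^{\eta sj}w_j^\eta$ for $s\in[s_*,d]$. The terms with $j\le-\log\sigma_1$ contribute at most $C_\eta\sigma_1^{-\eta s}\le C_\eta(\varphi^s)^{-\eta}$. There are at most $3+\log(\sigma_1/\sigma_d)\le C_\eta(1+T)e^{\eta\Xi}$ other non-zero terms, and each is at most $C(\varphi^s)^{-\eta}$. Finally $\log\varphi^s\ge T\Lambda(s)-d\,\Xi$. For $\eta\le1/(d+1)$, \eqref{eq:Xi} therefore yields
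\begin{align*}
\sum_{j\in\mathbb Z}e^{\eta sj}\,\E[w_j^\eta]\le C_\eta(1+T)\,e^{C_1\eta^2T-\eta T\Lambda(s)},
\end{align*}
where $C_\eta$ does not depend on $T$, and $C_1$ depends on neither $\eta$ nor $T$.

Choose $\eta$ with $C_1\eta\le\eps/4$. Then choose $T$ with $C_\eta(1+T)\le\frac12e^{\eta\eps T/4}$, and then $J$ with $e^{-\eta s_*J}\le\frac14\min_{s\in[s_*,d]}e^{-\eta T\Lambda(s)}$. By Lemma \ref{lemma:linear}(i) and Jensen's inequality, $c_j(L)\le Ce^{-\eta(d+2)j}$ for $j\ge1$ and large $L$. So \eqref{eq:c_limit} may be summed over $j$, and there is an $L_0\ge1$ such that
\begin{align}\label{eq:c_sum}
\sum_{j\ge-J}c_j(L)e^{\eta sj}\le e^{-\eta T(\Lambda(s)-\eps/2)}\qquad\text{for all }L>L_0,\ s\in[s_*,d].
\end{align}

\emph{Iteration.} Let $L>L_0$ and $t\ge T/L$, and write $s'=s(t-T/L)$. Then
\begin{align*}
s(t)L=s'L+T\bigl(\Lambda(s')-\eps+O(T/L)\bigr).
\end{align*}
Increase $L_0$ so that the term $O(T/L)$ is at most $\eps/2$. By \eqref{eq:g_recursion} and \eqref{eq:c_sum}, the bound \eqref{eq:g_claim} then holds at $(t,L)$ whenever it holds at all the pairs $(t-T/L,L-j)$, $j\ge-J$.

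Call a pair terminal if $L\le L_0$ or $t<T/L$. Each step raises $L$ by at most $J$, and $\sum_nT/(L+nJ)=\infty$. So from a given pair, every sequence of steps reaches a terminal pair within a bounded number of steps. It remains to check \eqref{eq:g_claim} at terminal pairs. If $L\le L_0$ it follows from $g\le1$. If $L>L_0$ and $t<T/L$, then Lemma \ref{lemma:linear}(i) gives
\begin{align*}
g(t,L)^{1/\eta}\le\int\min\bigl(1,C(e^L|y-x|)^{-d-2}\bigr)\,d\mu(y)\le Ce^{-s_0L},
\end{align*}
and $|s(t)-s_0|L$ is bounded.
\end{proof}

\subsection{The Upper Bound}

\begin{proposition}\label{prop:upper}
Suppose that $s_0>0$, and that for every $r\le1$ the support of $\mu$ can be covered by $Cr^{-s_0}$ balls of radius $r$. Then for each $t_1$, almost surely the upper local dimension of $\mu_{t_1}$ is at most $D_{s_0}(t_1)$ at $\mu_{t_1}$-almost every point.
\end{proposition}

\begin{proof}
This time let $s(t)$ solve $\dot s=\Lambda(s)+\eps$ with $s(0)=s_0$. For real $L\ge0$ let $\mathcal C_L$ be the grid of half-open cubes of side $e^{-L}$, and put
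\begin{align*}
h(t,L):=\E\sum_{U\in\mathcal C_L}\mu_t(U)^{1-\eta}.
\end{align*}
We will find $\eta\in(0,1)$ and $C_0$ such that
\begin{align}\label{eq:h_claim}
h(t,L)\le C_0e^{\eta s(t)L}\qquad\text{for all }t\le t_1,\ L\ge0.
\end{align}
The cubes of $\mathcal C_L$ with $\mu_{t_1}(U)\le e^{-(s(t_1)+\eps)L}$ then have expected total mass at most $C_0e^{-\eta\eps L}$. Borel--Cantelli along integer $L$ bounds the upper local dimension by $s(t_1)+\eps$, and we let $\eps\downarrow0$.

\emph{One step.} For $0\le m<d$ let $b_m=\sum_{i\le m}(\lambda_i-\lambda_{m+1})$ and $r_m=e^{\lambda_{m+1}T}$. The parallelepiped $\Psi_T([0,1]^d)$ can be covered by
\begin{align*}
C\prod_{i=1}^d\max(1,\sigma_i/r_m)\le Ce^{Tb_m+d\,\Xi}
\end{align*}
balls of radius $r_m/2$. Let $\mathcal N_m^L$ be the least number of balls of radius $r_m$ that cover $\Phi_T^L([0,1]^d)$. These variables are uniformly integrable for large $L$, by Lemma \ref{lemma:linear}(ii). The convergence in that lemma and \eqref{eq:Xi} give, for $\eta\le1/(d+1)$,
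\begin{align}\label{eq:cover}
\limsup_{L\to\infty}\E[(\mathcal N_m^L)^\eta]\le Ce^{\eta Tb_m+C\eta^2T},
\end{align}
with $C$ independent of $\eta$ and $T$.

Given $(t,L)$, choose $m$ with $\Lambda(s(t))=b_m+s(t)\lambda_{m+1}$. Set $L'=L+\lambda_{m+1}T$ and $t'=t-T/L'$, and suppose that $L'>0$ and $t'\ge0$. For $U\in\mathcal C_{L'}$ let $n_U$ be the number of cubes of $\mathcal C_L$ that meet $X_{t',t}(U)$. By subadditivity and concavity of $x\mapsto x^{1-\eta}$,
\begin{align}\label{eq:split}
\sum_{U\in\mathcal C_L}\mu_t(U)^{1-\eta}\le\sum_{U\in\mathcal C_{L'}}n_U^\eta\,\mu_{t'}(U)^{1-\eta}.
\end{align}
Each $n_U$ is independent of $\mu_{t'}$. Since $e^{-L}=r_me^{-L'}$, it is stochastically dominated by $3^d\mathcal N_m^{L'}$. Choose $\eta$ small, then $T$ large, and then $L_0$ large. By \eqref{eq:cover} we obtain, for $L>L_0$ and $t'\ge0$,
\begin{align*}
h(t,L)\le e^{\eta T(b_m+\eps/2)}h(t',L').
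\end{align*}

\emph{Iteration.} By the choice of $m$,
\begin{align*}
s(t')L'&=s(t)L'-T\bigl(\Lambda(s(t))+\eps+O(T/L')\bigr)\\
&=s(t)L-T\bigl(b_m+\eps+O(T/L')\bigr).
\end{align*}
So if $L_0$ is large enough, \eqref{eq:h_claim} at $(t',L')$ implies \eqref{eq:h_claim} at $(t,L)$. As before, the iteration reaches a pair with $L\le L_0$ or $t<T/L'$ in finitely many steps.

If $L\le L_0$, then $h(t,L)\le\sum_U(\E\mu_t(U))^{1-\eta}\le C$, because $\mu$ has compact support and $X_t(x)-x$ is Gaussian with covariance $tK(0)$. If $L>L_0$ and $t<T/L'$, use \eqref{eq:split} with $0$ in place of $t'$. By Lemma \ref{lemma:linear}(ii), and then by concavity and the covering hypothesis,
\begin{align*}
h(t,L)\le Ch(0,L')\le Ce^{\eta s_0L'}\le Ce^{\eta s(t)L}.
\end{align*}
This proves \eqref{eq:h_claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:KY}]
If $0<s_0<\delta$, then $\mu$-almost every $x$ satisfies the hypothesis of Proposition \ref{prop:lower}, with a constant depending on $x$. By Fubini's theorem, almost surely the lower local dimension of $\mu_t$ is at least $D_{s_0}(t)$ at $\mu_t$-almost every point. When $\delta=0$ no lower bound is needed.

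If $s_0>\delta$, then the compact sets
\begin{align*}
F_n=\{x:|x|\le n,\ \mu(B(x,r))\ge r^{s_0}/n\text{ for all }r\le1\}
\end{align*}
increase to a set of full measure. Taking a maximal $r$-separated subset shows that $F_n$ is covered by $C_nr^{-s_0}$ balls of radius $r$. So Proposition \ref{prop:upper} applies to the normalized restriction of $\mu$ to $F_n$. Since $\mu_t$ dominates the image of $\mu|_{F_n}$, its upper local dimension is at most $D_{s_0}(t)$ almost everywhere. Let $s_0\to\delta$ in both bounds.
\end{proof}

\section{Applications to Turbulent Transport}\label{sec:applications}

The Kraichnan model on $\R^d$, $d\ge2$, is the Brownian flow with covariance
\begin{align*}
K(z)=\int_{\R^d}\frac{\cos\langle\xi,z\rangle}{(1+|\xi|^2)^{(d+\zeta)/2}}\Bigl(a\,\frac{\xi\xi^\top}{|\xi|^2}+b\,\Bigl(\mathrm{Id}-\frac{\xi\xi^\top}{|\xi|^2}\Bigr)\Bigr)\,d\xi,
\end{align*}
where $a,b\ge0$ are not both zero. It is incompressible when $a=0$. The rough regime is $0<\zeta<2$, and for $\zeta>2$ the flow consists of diffeomorphisms \cite{LJR02}. We take $\zeta=2$, the case studied in \cite{Luo08,Kr26}. Expanding the cosine on $\{|\xi|\le1/|z|\}$ shows that Assumption \ref{assumption:flow} holds with
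\begin{align*}
\beta_L=\frac{|\mathbb S^{d-1}|}{d(d+2)}\bigl(3a+(d-1)b\bigr),\qquad\beta_N=\frac{|\mathbb S^{d-1}|}{d(d+2)}\bigl(a+(d+1)b\bigr).
\end{align*}
In particular $\Lambda(d)=-a|\mathbb S^{d-1}|/2$.

\begin{corollary}\label{corollary:kraichnan}
In the critical Kraichnan model, for each $t>0$ the following statements hold almost surely.
\begin{enumerate}[(i)]
\item If $a>0$, then a given absolutely continuous probability measure is carried to a singular measure of exact dimension $D_d(t)<d$.
\item If $a=0$, then the normalized surface measure of a given compact smooth hypersurface is carried to a measure of exact dimension $d-e^{-d\beta_Lt/2}$. The transported hypersurface has at least this Hausdorff dimension.
\item If $\lambda_1>0$, as is the case when $a=0$, then $X_t$ is not H\"older of any order greater than $e^{-\lambda_1t}$ on any ball.
\end{enumerate}
\end{corollary}

\begin{proof}
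Part (i) follows from Theorem \ref{theorem:KY} because $\Lambda(d)<0$. When $a=0$ we have $\Lambda(s)=(d-s)d\beta_L/2$ on $[d-1,d]$, which gives (ii). For (iii), place in each ball with rational center and radius a self-similar measure of exact dimension $\delta\in(0,e^{-\lambda_1t})$. Since $\Lambda(s)=\lambda_1s$ on $[0,1]$, its image has exact dimension $\delta e^{\lambda_1t}$. An $\alpha$-H\"older map multiplies Hausdorff dimension by at most $1/\alpha$.
\end{proof}

If $\lambda_1>0$ and $\delta>0$, then $D_\delta(t)$ converges as $t\to\infty$ to the unique zero of the concave function $\Lambda$ in $(0,d]$. This is the Kaplan--Yorke dimension of the linear flow $\Psi$. Theorem \ref{theorem:KY} thus describes the whole approach to that dimension, starting from any positive initial one.

Some questions remain. We do not know whether the canonical flow is H\"older at the exponent $(1-k)/(1+k)$ itself. For $d\ge2$ our results give only one-sided bounds on the optimal H\"older exponent and on the dimension of a transported set. On the circle a set of dimension $\delta\in(0,1)$ acquires dimension $p_t(\delta)$, which is strictly larger than the dimension $\delta e^{-t/2}$ acquired by a measure. We expect exceptional points to carry the dimension of transported sets in higher dimensions as well.

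\end{document}
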